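\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{mathtools,amssymb}
\usepackage[margin=1.12in]{geometry}
\usepackage{enumitem}
\usepackage{cite}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\Sph}{\mathbb S}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\norm}[1]{\lVert#1\rVert}
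\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2em}
\title[Blow-up for wave maps into the hyperbolic plane]{Blow-up and prescribed singular sets for wave maps into the hyperbolic plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A basic problem in the theory of wave maps asks whether negative curvature of the target prevents singularities in three space dimensions, as it does in two. We answer this question in the negative for the model target, the hyperbolic plane. For every $d\ge3$ there are smooth data, constant outside a ball, whose wave map from $\R^{1+d}$ into $\HH^2$ blows up in finite time. The same holds for every closed hyperbolic target. The blow-up can be faster than any given rate, and any closed subset of the time axis is the singular set of a weak wave map that conserves energy and momentum.
\end{abstract}

\maketitle

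\section{Introduction}

Wave maps are the Lorentzian counterpart of harmonic maps. Let $(N,h)$ be a complete Riemannian manifold, and give $\R^{1+d}$ the Minkowski metric $g=-\mathrm dt^2+|\mathrm dx|^2$. A map $u:\R^{1+d}\to N$ is a wave map if it is a critical point of the action
\[
\frac12\int\langle\partial^\alpha u,\partial_\alpha u\rangle_h\dd x\dd t .
\]
Smooth data that are constant outside a ball, with zero velocity there, determine a unique smooth solution for a short time. Its energy
\[
\mathcal E(t)=\frac12\int_{\R^d}\bigl(|\partial_tu|_h^2+|\nabla u|_h^2\bigr)\dd x
\]
is conserved. We say that \emph{global regularity} holds for $(d,N)$ if all such solutions remain smooth for all time. The energy is subcritical for $d=1$, critical for $d=2$, and supercritical for $d\ge3$. For general accounts see~\cite{SS1998,Tataru2004,Krieger2008}.

For $d=1$, global regularity holds for every target by the work of Gu~\cite{Gu1980}. In higher dimensions, solutions with small critical Sobolev norm are global. This was proved by Tao~\cite{Tao2001} for spheres, by Krieger~\cite{Krieger2003} for the hyperbolic plane when $d=3$, and by Tataru~\cite{Tataru2005} for a general class of targets.

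For large data the geometry of the target matters. When $d=2$, Struwe~\cite{Struwe2003} showed that an equivariant singularity produces a harmonic two-sphere. Such singularities occur for the target $\Sph^2$, by Krieger, Schlag, and Tataru~\cite{KST2008}, Rodnianski and Sterbenz~\cite{RS2010}, and Rapha\"el and Rodnianski~\cite{RR2012}. A negatively curved manifold contains no nonconstant harmonic sphere, and
\begin{equation}\label{eq:critical}
\text{global regularity holds for }(2,\HH^2).
\end{equation}
This was established without symmetry by Sterbenz and Tataru~\cite{ST2010}, Krieger and Schlag~\cite{KS2012}, and Tao~\cite{Tao2008}. The theorem of~\cite{ST2010} covers all closed negatively curved targets. For the harmonic map heat flow on a closed manifold, such targets exclude singularities in every dimension, by Eells and Sampson~\cite{ES1964}.

Much less is known in the supercritical range. Shatah~\cite{Shatah1988} found self-similar blow-up for $(3,\Sph^3)$, and Ghoul, Ibrahim, and Nguyen~\cite{GIN2018} obtained faster blow-up into spheres for $d\ge7$. In high dimensions there are also self-similar singularities for specially constructed rotationally symmetric targets of negative curvature. Cazenave, Shatah, and Tahvildar-Zadeh~\cite{CST1998} found one for $d=7$, and Donninger and Glogi\'c~\cite{DG2019} gave explicit examples for $d\ge8$. This mechanism is unavailable for negatively curved targets when $d=3$, where the profile of a smooth self-similar solution restricts to a harmonic sphere on the light cone.

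These results leave the following question:
\begin{equation}\label{eq:question}
\text{does global regularity hold for }(d,\HH^2)\text{ when }d\ge3?
\end{equation}
To our knowledge, blow-up from smooth data was not known for a hyperbolic target in any dimension, nor for any negatively curved target when $3\le d\le6$. We show that the answer to \eqref{eq:question} is negative for every $d\ge3$.

The idea comes from the counterexample of Jiang, Li, and Yu~\cite{JLY2026} to the codimension-three conjecture for stationary harmonic maps. They place a bubble along an axis and let its scale vanish to infinite order on a prescribed set. They then solve the equation radially outward from the axis, cut the solution off, and absorb the error into the target metric. Scales of this kind appear earlier in Simon's minimal hypersurfaces with prescribed singular sets~\cite{Simon2023}. We apply the idea along the time axis. Two features of the Lorentzian problem make this possible: the hyperbolic plane has a bubble moving along a horocycle, and the radial continuation is a well-posed problem, so the target metric need not be changed.

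\subsection{Main results}

Write $\HH^2=\{X+iY:Y>0\}$, with metric $Y^{-2}(\mathrm dX^2+\mathrm dY^2)$, and put $\Box=-\partial_t^2+\Delta$. The wave map equation for $u=X+iY$ is
\begin{equation}\label{eq:wm}
\Box u+\frac iY\,\partial^\alpha u\,\partial_\alpha u=0 .
\end{equation}
Set $\theta_\alpha=\partial_\alpha u/Y$ and $|\partial u|_h^2=\sum_\alpha|\theta_\alpha|^2$. We call $u$ a \emph{weak wave map} if $X,\log Y\in W^{1,2}_{\rm loc}$, $\theta_\alpha\in L^2_{\rm loc}$, and
\begin{equation}\label{eq:weak}
\partial^\alpha\theta_\alpha+i(\re\theta^\alpha)\theta_\alpha=0
\end{equation}
in distributions. For smooth maps this is equivalent to \eqref{eq:wm}. The stress--energy tensor is
\[
T_{\alpha\beta}=\re(\theta_\alpha\bar\theta_\beta)-\tfrac12g_{\alpha\beta}\,\theta^\gamma\bar\theta_\gamma .
\]

A \emph{flat scale} is a continuous function $\la:\R\to[0,1]$ that is smooth on $\{\la>0\}$ and satisfies there
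\begin{equation}\label{eq:flat}
|\partial_t^k\log\la|\le C_{k,\ep}\la^{-\ep}
\qquad\text{for all }k\ge1,\ \ep>0 .
\end{equation}
An example is $\la(t)=e^{-1/t^2}$. Every closed set $E\subset\R$ is the zero set of a flat scale, by Lemma~\ref{lem:scales}. We write
\[
S_E=E\times\{0\}\subset\R^{1+d}.
\]

\begin{theorem}\label{thm:main}
Let $d\ge3$, let $E\subset\R$ be closed, and let $\la$ be a flat scale with zero set $E$. There is a map $u:\R^{1+d}\setminus S_E\to\HH^2$, depending only on $t$ and $|x|$, such that:
\begin{enumerate}
\item $u$ is a smooth wave map, and $u(t,0)=t+i\la(t)$ for $t\notin E$;
\item for every $t\in E$,
\[
\dist_{\HH^2}\Bigl(u(t,x),\,t+\frac{i|x|}{\sqrt{d-2}}\Bigr)\longrightarrow0\qquad(x\to0),
\]
so that $\sing u=S_E$;
\item $|\partial u|_h\le C/|x|$ for $0<|x|\le1$;
\item $u$ is a weak wave map on all of $\R^{1+d}$, and $\partial^\alpha T_{\alpha\beta}=0$ there in distributions.
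\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:blowup}
Let $d\ge3$, let $N$ be a complete manifold of constant curvature $-1$ and dimension at least two, and let $\omega:[0,1)\to(0,\infty)$ be continuous. There are smooth radial data, constant outside a ball, whose wave map into $N$ is smooth on $([0,1]\times\R^d)\setminus\{(1,0)\}$, has no continuous extension to $(1,0)$, and satisfies
\[
|\partial_tu(t,0)|_h\ge\omega(t)\qquad(0\le t<1).
\]
In particular, global regularity fails for $(d,\HH^2)$ and for every closed hyperbolic target.
\end{corollary}

\begin{corollary}\label{cor:symmetric}
Let $d\ge3$, and let $N$ be a complete connected locally symmetric space. Global regularity holds for $(d,N)$ if and only if $N$ is flat.
\end{corollary}

By \eqref{eq:critical}, the range $d\ge3$ is sharp. The bound in Theorem~\ref{thm:main}(iii) is scale invariant, so the critical weak-$L^d$ norm of the derivative stays bounded near the singularity. The solutions are special. We do not claim that they are stable, and we do not treat general targets of variable negative curvature.

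\subsection{Outline of the construction}
Put $r=|x|$ and $n=d-2\ge1$. The starting point is the explicit solution
\begin{equation}\label{eq:singular}
u_*=t+\frac{ir}{\sqrt n}
\end{equation}
of \eqref{eq:wm}. It has locally finite energy and is singular along the whole time axis. We remove its singularity at the times outside $E$.

\smallskip
\noindent\emph{The radial correction.}
For radial maps, \eqref{eq:wm} is a hyperbolic system in two variables, and $r$ can serve as the evolution variable. Theorem~\ref{thm:correction} shows that a map whose tension vanishes to high enough order at $r=0$ can be corrected to an exact solution on $r>0$. This takes the place of the metric correction in~\cite{JLY2026}. The argument is of Fuchsian type, as in the work of Kichenassamy and Rendall on Gowdy spacetimes~\cite{KR1998,Rendall2000}. It also uses the classical pointwise bound for the null derivatives of a wave map in $1+1$ dimensions~\cite{Gu1980,SS1998}.

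\smallskip
\noindent\emph{The approximate map.}
A map $t+ie^{-W(r)}$ solves \eqref{eq:wm} exactly when $\Delta W+e^{2W}=0$. This is Emden's equation for the isothermal gas sphere. Since $d\ge3$, its regular solution approaches the singular solution at infinity. The varying bubble
\begin{equation}\label{eq:bubble}
u_0=t+i\la(t)e^{-W(r/\la(t))}
\end{equation}
therefore differs from $u_*$ by a positive power of $\la/r$. For a flat scale, $u_0$ is smooth on $r>0$, even at the times when the bubble disappears. Proposition~\ref{prop:construction} improves $u_0$ by radial integrations, each cycle gaining two powers of $r$, as in~\cite{JLY2026}. Finitely many cycles suffice, and no analyticity is needed.

\smallskip
\noindent\emph{The behavior at the axis.}
Proposition~\ref{prop:verification} shows that the exact solution is smooth across the axis where $\la>0$. It also shows that no energy or momentum flows into the axis. The bubble carries no energy in the limit $\la\to0$, so $E$ may have positive measure or interior points. Finite speed of propagation then gives data that are constant outside a ball.

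\smallskip
Section~\ref{sec:reduction} contains the radial correction, and Section~\ref{sec:construction} builds the approximate map. Section~\ref{sec:verification} examines the solution at the axis. The main results are deduced in Section~\ref{sec:main}.

\medskip
\noindent\textbf{AI usage.} This paper was written by an AI model. The proofs use no computer calculation.

\section{Reduction to an approximate wave map}\label{sec:reduction}

In this section we show that it is enough to solve the equation to finite order at the axis. Put $\Pi=\R\times(0,1]$, with coordinates $(t,r)$, and $D=r\partial_r$. For $m\in\R$, let $\cS^m$ be the space of smooth functions $f$ on $\Pi$ such that
\[
|\partial_t^kD^jf|\le C_{j,k,\ep}\,r^{m-\ep}\quad\text{on }\Pi
\qquad\text{for all }j,k\ge0,\ \ep>0 .
\]
The following rules are immediate and will be used without comment. We have $\cS^m\cS^{m'}\subset\cS^{m+m'}$ and $\log r\in\cS^0$. The operators $\partial_t$ and $D$ preserve $\cS^m$, while $\partial_r$ maps it to $\cS^{m-1}$. If a real $f\in\cS^0$ is bounded above, then $e^f\in\cS^0$. For $m>0$, integration in $r$ from $0$ maps $\cS^{m-1}$ to $\cS^m$, and
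\[
f\in\cS^m\quad\Longrightarrow\quad e^f-1\in\cS^m,\quad e^f-1-f\in\cS^{2m}.
\]

For a smooth radial map $u=X+iY$, define the normalized null derivatives and tension
\begin{equation}\label{eq:Z}
Z_\pm(u)=\frac rY(u_t\pm u_r),\qquad
\tau(u)=\frac{r^2}Y\Bigl(u_{rr}+\frac{n+1}ru_r-u_{tt}+\frac iY(u_r^2-u_t^2)\Bigr).
\end{equation}
On $r>0$, equation \eqref{eq:wm} says that $\tau(u)=0$.

\begin{theorem}\label{thm:correction}
Let $q=X_q+iY_q:\Pi\to\HH^2$ be smooth, and put $Q_\pm=Z_\pm(q)$. Suppose that, for some constants $K,C\ge0$,
\[
Y_q,\,Q_\pm\in\cS^0,\qquad |Q_\pm|\le K+Cr^{1/2},\qquad
\tau(q)\in\cS^m,\qquad m>n+K .
\]
Then there is a smooth map $u=X+iY:\R\times(0,\infty)\to\HH^2$ with $\tau(u)=0$ and
\[
X-X_q\in\cS^m,\qquad \log Y-\log Y_q\in\cS^m .
\]
\end{theorem}

\subsection{The system for the null derivatives}
For a pair $Z=(Z_+,Z_-)$ of complex numbers, put $|Z|=\max|Z_\pm|$ and
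\[
\cN_\pm(Z)=\frac{1-n}2Z_\pm+\frac{1+n}2Z_\mp\pm i(\re Z_\mp)Z_\pm .
\]
The linear part has modulus at most $n|Z|$. The quadratic term is a purely imaginary multiple of $Z_\pm$. Consider the system
\begin{equation}\label{eq:system}
r(\partial_r\mp\partial_t)Z_\pm=\cN_\pm(Z).
\end{equation}

\begin{lemma}\label{lem:null}
\leavevmode
\begin{enumerate}
\item For any smooth radial map $u$, the pair $Z=Z(u)$ satisfies
\begin{equation}\label{eq:system-tension}
r(\partial_r\mp\partial_t)Z_\pm=\cN_\pm(Z)\pm\tau(u).
\end{equation}
\item A smooth solution of \eqref{eq:system} on a convex region in $\{r>0\}$ equals $Z(u)$ for a map $u$ with $\tau(u)=0$. The map is unique up to $u\mapsto c_1u+c_2$, with $c_1>0$ and $c_2\in\R$.
\item Let smooth data, with all derivatives of order $\ge0$ bounded, be given on a line $r=\delta>0$. Then \eqref{eq:system} has a unique smooth solution on $\{r\ge\delta\}$. The solution and its derivatives are bounded on every strip $\delta\le r\le R$.
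\item For data of the same kind on $\{t=0,\ r\ge1\}$, there is a unique smooth solution on $\{t\ge0,\ r\ge1+t\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Differentiating the first formula in \eqref{eq:Z}, and rewriting the second, gives
\begin{align*}
r(\partial_r\mp\partial_t)Z_\pm&=Z_\pm\pm Z_\pm\im Z_\mp\pm\frac{r^2}Y(u_{rr}-u_{tt}),\\
\frac{r^2}Y(u_{rr}-u_{tt})&=\tau(u)-\frac{n+1}2(Z_+-Z_-)+iZ_+Z_- .
\end{align*}
Since $\im Z_\mp+iZ_\mp=i\re Z_\mp$, this proves (i).

For (ii), write $Z_\pm=a\pm b$ and $\theta=(a\dd t+b\dd r)/r$. Half the sum of the two equations \eqref{eq:system} is
\[
r(a_r-b_t)=a+i(b\re a-a\re b),
\qquad\text{that is,}\qquad
\mathrm d\theta=\re\theta\wedge\im\theta .
\]
Hence $\im\theta$ is closed, and $\im\theta=\mathrm d\log Y$ for a positive function $Y$. Then
\[
\mathrm d(Y\re\theta)=Y(\im\theta\wedge\re\theta+\mathrm d\re\theta)=0,
\]
so $Y\re\theta=\mathrm dX$. The map $u=X+iY$ has $\mathrm du/Y=\theta$, which means $Z(u)=Z$. By (i), $\tau(u)=0$. The only freedom lies in the two constants of integration.

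The system \eqref{eq:system} is semilinear and diagonal, with characteristics $t\pm r=\mathrm{const}$. Picard iteration along the characteristics gives a unique local solution. It continues, with all derivatives bounded, as long as $|Z|$ stays bounded. Along the characteristic for $Z_\pm$ the quadratic term does not change the modulus, so
\[
r\Bigl|\frac{\mathrm d}{\mathrm dr}|Z_\pm|\Bigr|\le n|Z| .
\]
By Gronwall's inequality, the supremum of $|Z|$ grows by a factor of at most $(r/\delta)^n$ in case (iii). In case (iv), both backward characteristics from a point of the region remain in the region, where $r\ge1$, and the factor is at most $e^{nt}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:correction}}
We start the radial evolution at $r=\delta$ with the data of $q$, and prove estimates that do not depend on $\delta$.

\begin{proof}
For $0<\delta<1$, let $Z$ be the solution of \eqref{eq:system} with $Z=Q$ on $r=\delta$. Put $z=Z-Q$ on $\R\times[\delta,1]$, and write $\norm{z(r)}=\sup_t|z(t,r)|$. All constants below are independent of $\delta$. We take $0<\ep<m-n-K$; in particular $m-\ep>1$.

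\emph{The uniform estimate.}
Subtracting \eqref{eq:system-tension} for $q$ from \eqref{eq:system} gives
\begin{equation}\label{eq:difference}
r(\partial_r\mp\partial_t)z_\pm\mp i(\re Z_\mp)z_\pm
=\frac{1-n}2z_\pm+\frac{1+n}2z_\mp\pm iQ_\pm\re z_\mp\mp\tau(q).
\end{equation}
The second term on the left does not affect $|z_\pm|$. Integration along the characteristics yields
\begin{equation}\label{eq:integral}
\norm{z(r)}\le\int_\delta^r\Bigl((n+K+Cs^{1/2})\norm{z(s)}+C_\ep s^{m-\ep}\Bigr)\frac{\mathrm ds}s .
\end{equation}
Since $s^{-1/2}$ is integrable and $m-\ep>n+K$, Gronwall's inequality gives
\begin{equation}\label{eq:gronwall}
\norm{z(r)}\le C_\ep\int_\delta^r\Bigl(\frac rs\Bigr)^{n+K}s^{m-\ep}\frac{\mathrm ds}s\le C_\ep r^{m-\ep}.
\end{equation}
In particular $|Z|\le K+Cr^{1/2}$, with a larger $C$.

\emph{Derivatives.}
We claim that $\norm{\partial_t^kz(r)}\le C_{k,\ep}r^{m-\ep}$ for all $k$ and $\ep$. Let $k\ge1$, and assume the claim for lower orders. The pair $y=\partial_t^kz$ vanishes on $r=\delta$, and \eqref{eq:difference} gives
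\[
r(\partial_r\mp\partial_t)y_\pm\mp i(\re Z_\mp)y_\pm
=\frac{1-n}2y_\pm+\frac{1+n}2y_\mp\pm iZ_\pm\re y_\mp+R_\pm,
\]
where
\[
|R_\pm|\le|\partial_t^k\tau(q)|
+C_k\sum_{j=1}^k|\partial_t^jQ||\partial_t^{k-j}z|
+C_k\sum_{j=1}^{k-1}|\partial_t^jz||\partial_t^{k-j}z|
\le C_{k,\ep}r^{m-\ep}.
\]
Here we used $Q\in\cS^0$ and the inductive hypothesis, both with $\ep/2$. Thus $y$ satisfies \eqref{eq:integral}, and hence \eqref{eq:gronwall}. This proves the claim. Equation \eqref{eq:difference} expresses $Dz$ in terms of $r\partial_tz$, $z$, $Q$, and $\tau(q)$. Induction on $j$ therefore gives
\[
|\partial_t^kD^jz|\le C_{j,k,\ep}r^{m-\ep}.
\]

By the Arzel\`a--Ascoli theorem, the solutions converge locally smoothly on $\Pi$ along a sequence $\delta\to0$. The limit, again called $Z$, solves \eqref{eq:system} and satisfies $Z-Q\in\cS^m$. Lemma~\ref{lem:null}(iii) extends it to $r\ge1$, and Lemma~\ref{lem:null}(ii) gives a map $u$ with $Z(u)=Z$ and $\tau(u)=0$.

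\emph{Normalization.}
Suppose that both coefficients of $\mathrm df$ lie in $\cS^{m-1}$. Since $m>1$, we have $f_t\to0$ as $r\to0$. It follows that $f-\int_0^rf_r$ has zero differential, so $f$ is a constant plus an element of $\cS^m$.

Let $\theta=\mathrm du/Y$ and $\theta_q=\mathrm dq/Y_q$. The coefficients of $\theta-\theta_q$ lie in $\cS^{m-1}$, and those of $\theta_q$ lie in $\cS^{-1}$. Since $\mathrm d\log(Y/Y_q)=\im(\theta-\theta_q)$, we can choose $c_1$ in Lemma~\ref{lem:null}(ii) so that $\log(Y/Y_q)\in\cS^m$. Then $Y-Y_q\in\cS^m$, and the coefficients of
\[
\mathrm d(X-X_q)=Y\re(\theta-\theta_q)+(Y-Y_q)\re\theta_q
\]
lie in $\cS^{m-1}$. A choice of $c_2$ gives $X-X_q\in\cS^m$.
\end{proof}

\section{Construction of the approximate map}\label{sec:construction}

We now produce maps to which Theorem~\ref{thm:correction} applies. Write $Y=re^{-v}$. Substitution in \eqref{eq:Z} gives
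\begin{equation}\label{eq:Z-v}
Z_\pm=e^v(X_t\pm X_r)+i\bigl(\pm(1-Dv)-rv_t\bigr),\qquad
\tau=e^vF_1-iF_2,
\end{equation}
where
\begin{align*}
F_1(X,v)&=(D+n-1+2Dv)X_r-r(X_{tt}+2v_tX_t),\\
F_2(X,v)&=D^2v+nDv-n+e^{2v}(X_t^2-X_r^2)-r^2v_{tt}.
\end{align*}
Let $W$ be the solution of
\[
W''+\frac{n+1}sW'+e^{2W}=0,\qquad W(0)=W'(0)=0,
\]
and put $V(\sigma)=\sigma+W(e^\sigma)$ and $v_*=\frac12\log n$. Fix a flat scale $\la$ with zero set $E$, and define
\begin{equation}\label{eq:v0}
v_0(t,r)=
\begin{cases}
V\bigl(\log(r/\la(t))\bigr),&t\notin E,\\
v_*,&t\in E.
\end{cases}
\end{equation}
The map $t+ire^{-v_0}$ is the bubble \eqref{eq:bubble} for $t\notin E$, and the singular solution \eqref{eq:singular} for $t\in E$.

\begin{proposition}\label{prop:construction}
There is a constant $K$, depending only on $d$, with the following property. For every even $m\ge2$ there is a smooth map $q=X+ire^{-v}:\Pi\to\HH^2$ such that
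\[
X-t\in\cS^2,\qquad v-v_0\in\cS^2,\qquad \tau(q)\in\cS^m,
\]
and
\[
re^{-v},\,Z_\pm(q)\in\cS^0,\qquad |Z_\pm(q)|\le K+C_mr^{1/2}.
\]
\end{proposition}

We first estimate $v_0$, and then invert the two radial operators that arise from linearizing $F_1$ and $F_2$.

\subsection{The bubble and its flat scale}
The next lemma is classical; see~\cite{Chandrasekhar1939,JL1973}. We include the short proof, since it shows where $d\ge3$ enters.

\begin{lemma}\label{lem:emden}
The function $W(|x|)$ is smooth on $\R^d$, and
\begin{equation}\label{eq:V}
V''+nV'+e^{2V}=n .
\end{equation}
There is $\gamma>0$ such that, for every $l\ge0$,
\[
|\partial_\sigma^l(V-\sigma)|\le C_le^{2\sigma}\quad(\sigma\le0),\qquad
|\partial_\sigma^l(V-v_*)|\le C_le^{-\gamma\sigma}\quad(\sigma\ge0).
\]
\end{lemma}
\begin{proof}
Near $s=0$ the solution $W$ is a convergent power series in $s^2$. This gives the behavior as $\sigma\to-\infty$, and the substitution $s=e^\sigma$ gives \eqref{eq:V}. Along \eqref{eq:V},
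\[
\frac{\mathrm d}{\mathrm d\sigma}\Bigl(\tfrac12V'^2+\tfrac12e^{2V}-nV\Bigr)=-nV'^2 .
\]
Since $n>0$, the expression in parentheses has compact sublevel sets in the $(V,V')$-plane. Hence the solution is global, and by LaSalle's principle it converges to the only equilibrium $(v_*,0)$. The characteristic equation there is $\mu^2+n\mu+2n=0$, and both roots have negative real part. The convergence is therefore exponential. The bounds for higher derivatives follow by differentiating \eqref{eq:V}.
\end{proof}

\begin{lemma}\label{lem:v0}
The function $v_0$ is smooth on $\Pi$ and belongs to $\cS^0$. The functions $e^{v_0}$ and $re^{-v_0}$ are bounded, and so they also belong to $\cS^0$.
\end{lemma}
\begin{proof}
Let $0<\ep\le\gamma$. By Lemma~\ref{lem:emden}, every derivative of $V-v_*$, including the function itself, is bounded by a constant times $e^{-\ep\sigma}$ on all of $\R$. At $\sigma=\log(r/\la)$ this factor equals $(\la/r)^\ep$. For $t\notin E$, the chain rule writes $\partial_t^kD^j(v_0-v_*)$ as a finite sum of such derivatives, each multiplied by a product of derivatives of $\log\la$. By \eqref{eq:flat}, each product is $O(\la^{-\ep/2})$. Hence
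\begin{equation}\label{eq:v0-bound}
|\partial_t^kD^j(v_0-v_*)|\le C_{j,k,\ep}\,\la(t)^{\ep/2}r^{-\ep}\qquad(t\notin E).
\end{equation}

Thus all these derivatives extend continuously by zero to $E\times(0,1]$. Let $f$ be one of the extensions, and let $t_0\in E$ and $t\notin E$. Let $t_1$ be the point of $E$ closest to $t$ in the closed interval between $t_0$ and $t$. The mean value theorem on the interval from $t_1$ to $t$, together with \eqref{eq:v0-bound} and the continuity of $\la$, gives $f(t,r)=o(|t-t_0|)$ as $t\to t_0$. So $\partial_tf$ exists and vanishes on $E\times(0,1]$, as does $\partial_rf$. By induction $v_0$ is smooth, and \eqref{eq:v0-bound} gives $v_0\in\cS^0$.

Finally, $e^{V(\sigma)}$ is comparable to $\min(1,e^\sigma)$. Therefore $e^{v_0}\le C$ and $re^{-v_0}\le C\max(r,\la)\le C$.
\end{proof}

\subsection{The radial inverses}
Define
\[
L_1=D+n-1+2(Dv_0),\qquad L_2=D^2+nD+2e^{2v_0}.
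\]

\begin{lemma}\label{lem:inverse}
For every $m>0$, each of the operators $L_1$ and $L_2$ maps $\cS^m$ onto $\cS^m$. Real sources have real preimages.
\end{lemma}
\begin{proof}
Both equations can be written as real systems
\[
D\Phi=M\Phi+f,\qquad f\in\cS^m,
\]
where for $L_2$ the unknown is $\Phi=(\eta,D\eta)$. Here $M=\cM(\log(r/\la(t)))$ for $t\notin E$ and $M=\cM(+\infty)$ for $t\in E$, with
\[
\cM=-(n-1)-2V'\qquad\text{or}\qquad
\cM=\begin{pmatrix}0&1\\-2e^{2V}&-n\end{pmatrix}.
\]
By Lemma~\ref{lem:v0}, $M\in\cS^0$.

In the first case the limits $\cM(-\infty)$ and $\cM(+\infty)$ are $-(n+1)$ and $-(n-1)$, which are nonpositive. In the second case $\cM(-\infty)$ has the simple eigenvalues $0$ and $-n$, and the eigenvalues of $\cM(+\infty)$ have negative real part. In all cases $\exp(\sigma\cM(\pm\infty))$ is bounded for $\sigma\ge0$. By Lemma~\ref{lem:emden}, $\cM-\cM(\pm\infty)$ is integrable on the half-line $\pm\sigma\ge0$. Apply Duhamel's formula and Gronwall's inequality on each half-line. They show that the propagator of $\Phi'=\cM\Phi$ from $\sigma_1$ to $\sigma_2$ is bounded uniformly in $\sigma_1\le\sigma_2$. A change of $\la$ only translates $\sigma$. So the propagator of $D\Phi=M\Phi$ toward larger $r$ is bounded uniformly in $t\in\R$.

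Let $\Phi^\delta$ be the solution with zero data on $r=\delta$. It is smooth on $\R\times[\delta,1]$, and for $0<\ep<m$,
\[
|\Phi^\delta(t,r)|\le C_\ep\int_\delta^rs^{m-\ep}\frac{\mathrm ds}s\le C_\ep r^{m-\ep}.
\]
The derivative $\partial_t^k\Phi^\delta$ solves the same system, with zero data and source
\[
\partial_t^kf+\sum_{j=1}^k\binom kj(\partial_t^jM)\,\partial_t^{k-j}\Phi^\delta .
\]
By induction on $k$, this source is $O(r^{m-\ep})$ for every $\ep$, and hence so is $\partial_t^k\Phi^\delta$. The equation then gives the same bound for $\partial_t^kD^j\Phi^\delta$. None of the constants depends on $\delta$. A subsequential limit as $\delta\to0$ is a solution in $\cS^m$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:construction}: the iteration}
\begin{proof}
We prove by induction that for each even $m\ge2$ there are real functions $X,v$ with
\begin{equation}\label{eq:induction}
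X-t,\ v-v_0\in\cS^2,\qquad F_1(X,v)\in\cS^{m-1},\qquad F_2(X,v)\in\cS^m .
\end{equation}
The first condition implies $X_r\in\cS^1$ and $X_t,v,e^v\in\cS^0$.

For $m=2$ take $X=t$ and $v=v_0$. Both $V$ and the constant $v_*$ solve \eqref{eq:V}, so
\[
F_1(t,v_0)=-2r\,\partial_tv_0\in\cS^1,\qquad
F_2(t,v_0)=-r^2\partial_t^2v_0\in\cS^2 .
\]

Assume \eqref{eq:induction}. By Lemma~\ref{lem:inverse}, choose $\phi\in\cS^{m-1}$ with $L_1\phi=-F_1(X,v)$. Put
\[
\xi(t,r)=\int_0^r\phi(t,s)\dd s\in\cS^m,\qquad \widetilde X=X+\xi .
\]
Then
\begin{align*}
F_1(\widetilde X,v)&=2\phi\,D(v-v_0)-r(\xi_{tt}+2v_t\xi_t)\in\cS^{m+1},\\
F_2(\widetilde X,v)&=F_2(X,v)+e^{2v}\bigl((2X_t+\xi_t)\xi_t-(2X_r+\phi)\phi\bigr)\in\cS^m .
\end{align*}
Next choose $\eta\in\cS^m$ with $L_2\eta=-F_2(\widetilde X,v)$. The function $H=e^{2v}(\widetilde X_t^2-\widetilde X_r^2)$ satisfies $H-e^{2v_0}\in\cS^2$. Since $2m\ge m+2$,
\begin{align*}
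F_2(\widetilde X,v+\eta)&=H(e^{2\eta}-1-2\eta)+2(H-e^{2v_0})\eta-r^2\eta_{tt}\in\cS^{m+2},\\
F_1(\widetilde X,v+\eta)&=F_1(\widetilde X,v)+2\widetilde X_rD\eta-2r\eta_t\widetilde X_t\in\cS^{m+1}.
\end{align*}
This is \eqref{eq:induction} with $m+2$ in place of $m$.

Let $q=X+ire^{-v}$ satisfy \eqref{eq:induction}. By \eqref{eq:Z-v} and Lemma~\ref{lem:v0}, we have $\tau(q)\in\cS^m$ and $re^{-v},Z_\pm(q)\in\cS^0$. Moreover,
\[
Z_\pm(q)-\bigl(e^{v_0}\pm i(1-Dv_0)\bigr)\in\cS^1 .
\]
The last assertion of the proposition follows with
\[
K=\sup_{\sigma\in\R}\bigl(e^{V(\sigma)}+|1-V'(\sigma)|\bigr),
\]
which is finite and independent of $m$.
\end{proof}

\section{Verification at the axis}\label{sec:verification}

The previous sections give a solution on $r>0$. We now regard it as a map on $\R^{1+d}$ and determine its behavior on the line $x=0$.

\begin{proposition}\label{prop:verification}
Let $u=X+ire^{-v}$ be smooth on $\R\times(0,\infty)$, with
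\begin{equation}\label{eq:expansion}
\tau(u)=0,\qquad X-t\in\cS^2,\qquad v-v_0\in\cS^2 .
\end{equation}
Then $u(t,|x|)$ extends to $\R^{1+d}\setminus S_E$ and has all the properties stated in Theorem~\ref{thm:main}.
\end{proposition}

The proposition is the combination of the next three lemmas, in which $u$ satisfies \eqref{eq:expansion}.

\subsection{Smoothness at the regular times}

\begin{lemma}\label{lem:smooth}
Near every point $(t_0,0)$ with $t_0\notin E$, the map $u$ extends to a smooth wave map, and $u(t,0)=t+i\la(t)$.
\end{lemma}
\begin{proof}
Near $(t_0,0)$ we have
\[
Y=\la(t)e^{-W(|x|/\la(t))}\,e^{-(v-v_0)},
\]
and the factor in front of $e^{-(v-v_0)}$ is smooth and positive. If $f\in\cS^2$, then $f(t,|x|)$ and its first derivatives tend to zero at the axis. Its second Cartesian derivatives are $O(r^{-\ep})$ for every $\ep$. Hence it lies in $W^{2,p}_{\rm loc}$ for all $p<\infty$, and so in $C^{1,1/2}$. The same applies to each $\partial_t^kf$.

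Consequently $u(t,0)=t+i\la(t)$, and $\partial_t^ku\in C^{1,1/2}\cap W^{2,2}$ near $(t_0,0)$ for every $k$. In particular \eqref{eq:wm} holds across the axis in distributions. Write it as
\begin{equation}\label{eq:elliptic}
(\partial_t^2+\Delta)u=2\partial_t^2u-\frac iY\,\partial^\alpha u\,\partial_\alpha u .
\end{equation}
Suppose that, for some $j\ge1$, all the functions $\partial_t^ku$ are locally in $C^{j,1/2}$. Then every $t$-derivative of the right side of \eqref{eq:elliptic} is locally in $C^{j-1,1/2}$. Interior Schauder regularity for the Laplacian on $\R^{1+d}$ puts all $\partial_t^ku$ locally in $C^{j+1,1/2}$. Induction on $j$ proves smoothness.
\end{proof}

\subsection{Energy, the weak equation, and the singular times}
Since $\log Y=\log r-v$,
\begin{equation}\label{eq:theta}
r\theta_t=e^vX_t-irv_t,\qquad r\theta_r=e^vX_r+i(1-Dv).
\end{equation}

\begin{lemma}\label{lem:weak}
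Assertions \textup{(ii)} and \textup{(iii)} of Theorem~\ref{thm:main} hold, and $u$ is a weak wave map on $\R^{1+d}$.
\end{lemma}
\begin{proof}
The functions $e^{v_0}$ and $Dv_0$ are bounded, and $X_r,rv_t\in\cS^1$. So both expressions in \eqref{eq:theta} are bounded on $\Pi$, which is (iii).

On $\Pi$ we have $cr\le Y\le C$. Hence $X$ and $\log Y$ are locally $O(1+|\log r|)$, and their derivatives are $O(1/r)$. Since $d\ge3$, the function $r^{-2}$ is locally integrable. Integrate by parts against a test function on $\{r>\delta\}$. The boundary terms for $X$ and $\log Y$ are $O(\delta^{d-1}|\log\delta|)$, and the boundary term for \eqref{eq:weak} is $O(\delta^{d-2})$. Letting $\delta\to0$ shows that $X,\log Y\in W^{1,2}_{\rm loc}$ and that \eqref{eq:weak} holds on $\R^{1+d}$.

If $t\in E$, then $v_0=v_*$, and \eqref{eq:expansion} gives
\[
X=t+O(r^{3/2}),\qquad Y=\frac r{\sqrt n}\bigl(1+O(r)\bigr).
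\]
The hyperbolic distance from $u$ to $t+ir/\sqrt n$ is therefore $O(r^{1/2})$. In particular $u(t,x)$ leaves every compact subset of $\HH^2$ as $x\to0$. Since $u$ is continuous off $S_E$, it is not essentially bounded in any neighborhood of $(t,0)$. Together with Lemma~\ref{lem:smooth}, this gives $\sing u=S_E$.
\end{proof}

\subsection{Conservation of energy and momentum}
For $d=3$ the bound $|T|\le Cr^{-2}$ would allow a source of energy on the axis. A computation of the flux excludes it.

\begin{lemma}\label{lem:stress}
We have $\partial^\alpha T_{\alpha\beta}=0$ in distributions on $\R^{1+d}$.
\end{lemma}
\begin{proof}
The identity holds classically on $r>0$, and $T\in L^1_{\rm loc}$. Let $(\zeta^0,\zeta)$ be a test vector field, with spatial part $\zeta$. By radial symmetry, integration by parts on $\{r>\delta\}$ leaves, up to sign, the boundary term
\[
\delta^{d-1}\int_\R\int_{\Sph^{d-1}}
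\Bigl(T_{rt}(t,\delta)\,\zeta^0(t,\delta\nu)+T_{rr}(t,\delta)\,\nu\cdot\zeta(t,\delta\nu)\Bigr)\dd\nu\dd t .
\]
By \eqref{eq:theta},
\[
r^2T_{rt}=e^{2v}X_tX_r-rv_t(1-Dv)\in\cS^1,
\]
so the first part is $O(\delta^{d-5/2})$. In the second part $r^2T_{rr}$ is bounded. Since $\nu$ has mean zero on the sphere, $\int\nu\cdot\zeta(t,\delta\nu)\dd\nu=O(\delta)$. The second part is therefore $O(\delta^{d-2})$. Both tend to zero.
\end{proof}

\section{Proofs of the theorem and its corollaries}\label{sec:main}

We first assemble the solution on Minkowski space. We then choose the scale and modify the solution far from the axis.

\subsection{The wave map with prescribed singular set}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $K$ be the constant in Proposition~\ref{prop:construction}, and choose an even integer $m>n+K$. The corresponding map $q$ satisfies the hypotheses of Theorem~\ref{thm:correction}. Since $m\ge2$, the resulting exact solution satisfies \eqref{eq:expansion}. Proposition~\ref{prop:verification} completes the proof.
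\end{proof}

\subsection{Arbitrary rates and finite-energy data}

\begin{lemma}\label{lem:scales}
Let $E\subset\R$ be closed, and let $b:\R\setminus E\to(0,\infty)$ be continuous. There is a flat scale with zero set $E$ and with $\la\le b$ on $\R\setminus E$.
\end{lemma}
\begin{proof}
Choose nonnegative functions $\chi_j\in C_c^\infty(\R\setminus E)$, $j\ge1$, whose positivity sets cover $\R\setminus E$. After multiplying them by small positive constants, we may assume $\norm{\chi_j}_{C^j}\le2^{-j}$ and $\chi_j\le2^{-j}b$. Then $\mu=\sum_j\chi_j$ is smooth with all derivatives bounded, vanishes exactly on $E$, and satisfies $\mu\le\min(1,b)$. Put $\la=e^{-1/\mu}$ off $E$ and $\la=0$ on $E$. Then $\la\le\mu$, and
\[
|\partial_t^k\log\la|\le C_k\mu^{-k-1}\le C_{k,\ep}e^{\ep/\mu}=C_{k,\ep}\la^{-\ep}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:truncation}
Let $u$ be as in Theorem~\ref{thm:main}, and let $T>0$. There is a radial map $\widetilde u$ on $([0,T]\times\R^d)\setminus S_E$ that is a smooth wave map, equals $u$ for $r\le1$, and is constant for all large $r$.
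\end{lemma}
\begin{proof}
Put $R=2T+2$, and let $\chi$ be smooth with $\chi=1$ on $[0,R]$ and $\chi=0$ on $[R+1,\infty)$. By Lemma~\ref{lem:null}(iv), solve \eqref{eq:system} on $\{0\le t\le T,\ r\ge1+t\}$ with data $\chi(r)Z_\pm(u)(0,r)$. By finite speed of propagation, the solution equals $Z(u)$ for $1+t\le r\le R-t$, and it vanishes for $r\ge R+1+t$. Lemma~\ref{lem:null}(ii) gives a wave map that equals $u$ on the first of these sets and is constant on the second. Since $R-t\ge2+t$, this map joins smoothly with the restriction of $u$ to $r\le R-t$.
\end{proof}

\begin{remark}
If $E\subset(0,T)$ is compact, then $\widetilde u$ is a weak wave map with smooth data, constant outside a ball, and singular set $S_E$. Its energy is continuous in $t$, by Theorem~\ref{thm:main}(iii) and dominated convergence. By Theorem~\ref{thm:main}(iv) the energy is the same at every time, including the singular times.
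\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:blowup}]
Use Lemma~\ref{lem:scales} to choose a flat scale with zero set $\{1\}$ and $\la\le1/\omega$ on $[0,1)$. Let $\widetilde u$ be given by Theorem~\ref{thm:main} and Lemma~\ref{lem:truncation} with $T=1$. Its data at $t=0$ are smooth, and
\[
|\partial_t\widetilde u(t,0)|_h=\frac{\sqrt{1+\la'(t)^2}}{\la(t)}\ge\omega(t)\qquad(0\le t<1).
\]
The universal cover of $N$ is a hyperbolic space, so there is a totally geodesic isometric immersion $\pi:\HH^2\to N$. The composition $\pi\circ\widetilde u$ is a wave map whose derivatives have the same norms. By uniqueness, it is the smooth solution with its data on $[0,1)$.

By Theorem~\ref{thm:main}(ii), the curve $s\mapsto\pi\circ\widetilde u$ evaluated at $t=1$, $r=e^{-s}$ is asymptotic to the unit-speed geodesic $s\mapsto\pi(1+ie^{-s}/\sqrt n)$ as $s\to\infty$. A unit-speed geodesic cannot remain in an arbitrarily small ball, so it has no limit. Hence $\pi\circ\widetilde u$ has no continuous extension to $(1,0)$.
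\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:symmetric}]
If $N$ is flat, wave maps lift to solutions of the linear wave equation in Euclidean space, and they are global.

Otherwise the universal cover of $N$ is a symmetric space with a factor of noncompact or compact type. Any restricted root of this factor determines a two-dimensional Lie triple system, and hence a complete totally geodesic surface of nonzero constant curvature; see~\cite{Helgason1978}. Multiplying the target metric by a constant does not change the equation. So we may assume that there is a totally geodesic isometric immersion of $\HH^2$ or of $\Sph^2$ into $N$. In the first case Corollary~\ref{cor:blowup} gives blow-up.

In the second case we use the theorem of Rodnianski and Sterbenz~\cite{RS2010}. It provides a wave map from $[0,T)\times\R^2$ to $\Sph^2$, with smooth data and $T<\infty$, whose gradient is unbounded near $(T,0)$. Regard it as a map on $[0,T)\times\R^d$ that is independent of $d-2$ variables, and let $(f_0,f_1)$ be its data. Choose $\chi\in C_c^\infty(\R^d)$ with $\chi=1$ on $B_{T+1}$. The data
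\[
x\longmapsto\bigl(f_0(\chi(x)x),\ \chi(x)f_1(\chi(x)x)\bigr)
\]
are constant outside a ball and unchanged on $B_{T+1}$. By finite speed of propagation, their solution cannot be smooth up to time $T$.
\end{proof}

\end{document}
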